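\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\oo}{{\circ\circ}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Par}[Thm]{\ }
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{Thm}

\begin{document}

\title{Local uniformization and extension of scalars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Abhyankar valuations can be uniformized in every dimension and characteristic. Over a valued ground field, many other valuations become Abhyankar once the ground field is enlarged, including valuations of maximal transcendence defect. We prove that, over an algebraically closed ground field, all of these admit polystable local uniformization. No extension of the function field is needed, and there is no restriction on the dimension or the characteristic. In the immediate case this extends henselian rationality from curves to this class in all dimensions. We also prove that a stable form of the local uniformization problem for arbitrary rank one valuations reduces to valuations that are of this kind over the algebraic closure of an Abhyankar subfield. For these we obtain uniformization after a finite extension of that subfield. Descent along this extension remains open.
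\end{abstract}

\section*{Introduction}

Zariski proved that, in characteristic zero, the singularities of a variety can be removed along any given valuation (\cite{Za}). This statement, {\em local uniformization}, is the local counterpart of Hironaka's theorem (\cite{Hi}). In positive characteristic both are known in dimension at most three (\cite{CP}), and Perry and Schreieder have recently sketched a proof of resolution when the characteristic is large compared with the dimension (\cite{PS}). In general one has to enlarge the function field (\cite{dJ}, \cite{KK2}, \cite{Te2}).

\medskip

Bravo, Encinas and Pascual-Escudero showed in \cite{BEP} that the main invariant of constructive resolution can be recovered from the arcs of the variety in any characteristic. That invariant is too coarse in characteristic $p$, and they suggest looking at arcs for the missing information. Here we take up this suggestion for generalized arcs, that is, for points with values in a spherically complete field, such as a field of power series with real exponents. We do not attach a number to each arc. We use the automorphisms of the field, which permute the arcs defining a given valuation.

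\medskip

{\bf Valuations and transcendence defect}

\medskip

Local uniformization reduces to valuations of rank one (\cite{NS}), and we consider only these. The {\em transcendence defect} of a valued function field $K/F$ is the part of its transcendence degree that is not accounted for by the residue field and the value group. If it is zero, the valuation is called {\em Abhyankar}. Over a perfect trivially valued field, such valuations were uniformized in all dimensions by Knaf and Kuhlmann (\cite{KK1}). At the opposite end lie the {\em immediate} extensions, in which neither the residue field nor the value group grows.

\medskip

Suppose that $F$ is algebraically closed and nontrivially valued. Local uniformization over $F$ is then a local form of the semistable reduction problem (see \cite{Te4}). In general it is known after an alteration (\cite{Te3}). For immediate extensions of transcendence degree one it is the henselian rationality theorem of Kuhlmann (\cite{Ku2}) and Temkin (\cite{Te1}); see also the recent work of Ducros and Loeser (\cite{DL}). The inductions in \cite{KK2} and \cite{Te2} apply this theorem to one variable at a time, and each step enlarges the field generated by the remaining variables.

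\medskip

{\bf Extension of scalars}

\medskip

If $C/F$ is an extension of valued fields, the tensor norm on $K\otimes_FC$ defines a valued function field $K_C/C$. Its transcendence defect can be smaller than that of $K/F$. We call $K/F$ {\em geometrically Abhyankar} if it drops to zero for some $C$ (Definition \ref{def:GA}).

\medskip

For complete $F$, this class contains every valued function field in one variable. In higher dimension it contains the Abhyankar valuations, and all valuations that are determined by a finite dimensional space of functions in the sense of Proposition \ref{prop:class}. It is stable under finite extensions, however wild. It contains immediate extensions of every transcendence degree (Example \ref{ex:series}).

\medskip

{\bf About the results in this paper}

\medskip

Write $K^\circ$ for the valuation ring of $K$. Our main result holds in equal and in mixed characteristic.

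\medskip

{\bf Theorem \ref{thm:main}.} {\em Let $F$ be algebraically closed and nontrivially valued, and let $K/F$ be geometrically Abhyankar of transcendence degree $N$. Then every finite subset of $K^\circ$ lies in an $F^\circ$-subalgebra of $K^\circ$, with fraction field $K$, which is \'etale over
$$F^\circ[X_1,\ldots,X_{N-r},T_1,T_1',\ldots,T_r,T_r']/\langle T_1T_1'-\gamma,\ldots,T_rT_r'-\gamma\rangle$$
for some $r\geq 0$ and some nonzero $\gamma\in F^\circ$. If $K$ and $F$ have the same value group, one can take $r=0$. If $K/F$ is immediate, then $K$ lies in the henselization of a purely transcendental subfield $F(X_1,\ldots,X_N)$.}

\medskip

The proof treats all the variables at once. For spherically complete $C$, the automorphisms of $C/F$ act on the special fiber of a model of $K_C$ through a solvable algebraic group, and the field of invariants is the residue field of $K$. Hence the directions created by the extension of scalars form a product of affine lines and punctured lines. Over these lie discs and circles, which can be enlarged slightly, and after this enlargement the model descends to $F$.

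\medskip

The second result explains the place of this class in the general problem. Call $K/\Lambda$ {\em potentially Abhyankar} if $K\overline E/\overline E$ is immediate and geometrically Abhyankar for some Abhyankar subextension $E/\Lambda$. We work with {\em stable uniformization} (Definition \ref{def:stable}). This is a weak form of local uniformization, in which one may adjoin Gauss variables to $K$ and use smooth schemes of larger dimension.

\medskip

{\bf Theorem \ref{thm:reduction}.} {\em Let $n\geq 0$. Consider finitely generated extensions, of transcendence defect at most $n$, of spherically complete nontrivially valued fields. If the potentially Abhyankar ones are stably uniformizable, then all of them are.}

\medskip

By Theorem \ref{thm:main}, a potentially Abhyankar valuation is uniformized after a finite extension of the Abhyankar subfield $E$ alone (Corollary \ref{cor:core}). We have not been able to remove this extension, so we do not prove local uniformization in general. For the stable form of the problem, the two theorems show that this descent is the only missing step.

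\medskip

Several of our tools are borrowed. The multiplicativity of the tensor norm over an algebraically closed field is due to Poineau (\cite{Poi}), and we reprove it in the form that we need. The structure theorem for solvable group actions is due to Popov (\cite{Pop}), who builds on work of Rosenlicht. The use of ultraproducts to produce spherically complete fields comes from the model theory of valued fields (see for instance \cite{JK}).

\medskip

{\bf How the paper is organized}

\medskip

Section \ref{sec:fields} fixes the notation and lists the results that we quote. Extension of scalars is studied in section \ref{sec:scalars}, and the action of the automorphism group in section \ref{sec:aut}. Theorem \ref{thm:reduction} is proven in section \ref{sec:reduction}, which does not depend on section \ref{sec:aut}. Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}, its consequence for varieties over a perfect field, and an example.

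\section{Valued function fields}\label{sec:fields}

\begin{Par}{\bf Notation.}
A {\em valued field} is a field $K$ with a non-archimedean absolute value $|\cdot|:K\to\mathbb{R}_{\geq0}$. We write $K^\circ$, $K^\oo$ and $\widetilde K$ for its valuation ring, maximal ideal and residue field, and $\widehat K$ for its completion. An algebraic closure $\overline K$ always carries an extension of the absolute value. The absolute value of a tuple, or of a polynomial, is the maximum of those of its entries, or of its coefficients.

For a finitely generated extension $K/\Lambda$ of valued fields, set
$$\rho(K/\Lambda)=\trdeg(\widetilde K/\widetilde\Lambda)+\dim_{\mathbb Q}\big(|K^\times|/|\Lambda^\times|\big)\otimes\mathbb{Q},\qquad d(K/\Lambda)=\trdeg(K/\Lambda)-\rho(K/\Lambda).$$
Both numbers are additive in towers, and the {\em transcendence defect} $d$ is nonnegative by Abhyankar's inequality. The extension is {\em Abhyankar} if $d=0$. A {\em core} of $K/\Lambda$ is an Abhyankar subextension $E/\Lambda$ with $\rho(K/E)=0$. Cores exist. For any core, $K\overline E/\overline E$ is immediate of transcendence degree $d(K/\Lambda)$.
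\end{Par}

\begin{Par}\label{par:gauss}{\bf Gauss variables.}
Nonzero elements $a_1,\ldots,a_l$ of a valued extension of $K$ are {\em Gauss variables} over $K$ if $|\sum c_\alpha a^\alpha|=\max|c_\alpha a^\alpha|$ for all $c_\alpha\in K$. We then call $K(a_1,\ldots,a_l)$ a {\em Gauss extension} of $K$, with radii $|a_i|$. It has $\rho=l$. The property is preserved if $K$ is replaced by $\overline K$ or $\widehat K$, or if each $a_i$ is replaced by an element $a_i'$ with $|a_i'-a_i|<|a_i|$. We use three elementary facts.
\begin{enumerate}
\item An extension is Abhyankar if and only if it has a transcendence basis of Gauss variables. Such a basis can be found in any subalgebra with the same fraction field.
\item A nonzero element $b$ is either a Gauss variable over $\overline K$, or satisfies $|b-\alpha|<|b|$ for some $\alpha\in\overline K$. To see this, factor polynomials over $\overline K$.
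\item Let $\rho(K/E)=0$, let $K'=K(a_1,\ldots,a_l)$ be a Gauss extension, and let $E\subset B\subset K'$. Suppose that $|a_i-\alpha_i|<|a_i|$ for some elements $\alpha_i$ algebraic over $B$. Then $\rho(B/E)=l$ and $\rho(K'/B)=0$, because the $\alpha_i$ are Gauss variables over $E$.
\end{enumerate}
\end{Par}

\begin{Par}\label{par:quoted}{\bf Results that we quote.}
\begin{enumerate}
\item (Robinson, \cite{Ro}.) Let $F$ be algebraically closed and nontrivially valued. If a finite system of conditions $P=0$ and $|Q|<|Q'|$, given by polynomials over $F$, has a solution in a valued extension of $F$, then it has one in $F$.
\item (Kaplansky, \cite{Ka}.) A valued field is spherically complete if and only if it has no proper immediate extension. The maximal immediate extension of an algebraically closed valued field is algebraically closed, and it is unique up to isometric isomorphism over that field.
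\item (Stability.) Let $C$ be algebraically closed with $|C^\times|=\mathbb{R}_{>0}$, and let $L/C$ be Abhyankar. Then $L^\circ$ is a localization of a finitely generated $C^\circ$-algebra. Indeed, $L$ is finite over a Gauss extension $C(t)$ with radii $1$. The field $C(t)$ is defectless (\cite[Theorem 1.1]{Ku1}) and all ramification indices are $1$. So the integral closure of $C(t)^\circ$ in $L$ is a finite module (\cite[VI, \S8.5, Th\'eor\`eme 2]{Bou}).
\item (Popov, \cite[Theorem 3]{Pop}.) Let a connected solvable linear algebraic group act on an irreducible variety over an algebraically closed field of any characteristic. Then some stable dense open subset is isomorphic to $Y\times\mathbb{A}^m\times\mathbb{G}_m^r$, in such a way that the projection to $Y$ is a geometric quotient.
\end{enumerate}
\end{Par}

\section{Extension of scalars}\label{sec:scalars}

In this section and the next, $F$ is an algebraically closed, nontrivially valued field with residue field $k$, and $K/F$ is a finitely generated extension of transcendence degree $N$.

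\begin{Par}\label{par:tensor}{\bf The tensor norm.}
We say that $K$ is {\em separated} over $F$ if $K$ and $\widehat F$ are linearly disjoint over $F$. Since $F$ is algebraically closed, this just means that $\trdeg(K\widehat F/\widehat F)=N$. It is automatic if $F$ is complete.

Assume that $K$ is separated. For each $\lambda>1$, any finite dimensional $F$-subspace $V\subset K$ has a basis $(v_j)$ which is {\em $\lambda$-orthogonal}, meaning that $|\sum a_jv_j|\geq\lambda^{-1}\max|a_jv_j|$ for all $a_j\in F$. For this and the other standard facts on normed spaces used below, see \cite[Chapter 2]{BGR}. Given a valued extension $C/F$ and $f\in K\otimes_FC$, let $\|f\|$ be the infimum of $\max|u_i||c_i|$ over all expressions $f=\sum u_i\otimes c_i$. For a $\lambda$-orthogonal family $(v_j)$ one has
\begin{equation}\label{eq:orth}
\lambda^{-1}\max|v_j||c_j|\leq\Big\|\sum v_j\otimes c_j\Big\|\leq\max|v_j||c_j|.
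\end{equation}
The construction is transitive in $C$, and orthogonal families remain orthogonal after a further extension of scalars.
\end{Par}

\begin{Lemma}\label{lem:spec}
Let $K$ be separated over $F$, let $f_1,\ldots,f_s\in K\otimes_FC$, and let $\lambda>1$. There are a finitely generated $F$-subalgebra $D\subset C$, with all $f_i\in K\otimes D$, and an $F$-homomorphism $\phi:D\to F$, whose $K$-linear extension $\phi:K\otimes D\to K$ satisfies
$$\lambda^{-1}\|f_i\|\leq|\phi(f_i)|\leq\lambda\|f_i\|\qquad(i=1,\ldots,s).$$
In particular, $\|\cdot\|$ is a multiplicative norm.
\end{Lemma}

\begin{proof}
Put $\mu=\lambda^{1/2}$. Write $f_i=\sum_jv_j\otimes c_{ij}$ with $(v_j)$ $\mu$-orthogonal, and let $D=F[c_{ij}]$. As $|F^\times|$ is dense in $\mathbb{R}_{>0}$, \ref{par:quoted} (1) gives a homomorphism $\phi$ with $\mu^{-1}|c_{ij}|\leq|\phi(c_{ij})|\leq\mu|c_{ij}|$. The estimate now follows from (\ref{eq:orth}), which also shows that $\|\cdot\|$ is a norm. For multiplicativity, apply the estimate to $f$, $g$ and $fg$, and let $\lambda$ tend to $1$.
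\end{proof}

We denote by $K_C$ the fraction field of $K\otimes_FC$, with the absolute value $\|\cdot\|$. Applying Lemma \ref{lem:spec} to numerators and denominators, we can specialize in the same way any finite set of elements of $K_C$.

\begin{Def}\label{def:GA}
The extension $K/F$ is {\em geometrically Abhyankar} if it is separated and $K_{C'}/C'$ is Abhyankar for some valued extension $C'/F$.
\end{Def}

\begin{Par}\label{par:C}{\bf The field $C$ and the algebra $\cA$.}
Until the end of section \ref{sec:aut}, we fix an algebraically closed, spherically complete extension $C/F$ with value group $\mathbb{R}_{>0}$ and residue field $k$. To construct one, adjoin Gauss variables whose radii form a $\mathbb{Q}$-basis of $\mathbb{R}_{>0}/|F^\times|$, and take a maximal immediate extension of the algebraic closure.

A finite dimensional normed space over $C$ has an orthonormal basis, and the distance from a vector to a subspace is attained. For separated $K$, set
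$$\cA=\{f\in K\otimes C:\|f\|\leq1\}\,/\,\{f\in K\otimes C:\|f\|<1\}.$$
This is a domain containing $\widetilde K$, and its fraction field is $\widetilde{K_C}$.
\end{Par}

\begin{Lemma}\label{lem:indep}
If $K/F$ is geometrically Abhyankar, then $K_C/C$ is Abhyankar.
\end{Lemma}

\begin{proof}
Take $C'$ as in Definition \ref{def:GA}, and a common valued extension $C''$ of $C$ and $C'$ over $F$. By \ref{par:gauss} (1), there are $N$ elements of $K\otimes C'$ whose monomials are orthogonal over $C'$. These monomials remain orthogonal over $C''$. Hence the residue field of $K_{C''}$ has transcendence degree $N$ over $\widetilde{C''}$.

Orthonormal families in $K\otimes C$ also remain orthonormal over $C''$. So this residue field is the fraction field of $\cA\otimes_k\widetilde{C''}$, and therefore $\trdeg_k\cA=N$.
\end{proof}

\begin{Prop}\label{prop:class}
A separated extension $K/F$ is geometrically Abhyankar in each of the following cases.
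\begin{enumerate}
\item $K$ is finite over a geometrically Abhyankar extension of $F$.
\item $N=1$.
\item The valuation is determined by a finite dimensional $F$-subspace $V$ generating $K$, in the following sense: every absolute value on $F[V]$ that extends that of $F$ and is at most $|\cdot|$ on $V$, is at most $|\cdot|$ on $F[V]$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) A finite extension of an Abhyankar extension of $C$ is Abhyankar.

(2) Take $x\in K\setminus F$, so that $r=\dist(x,F)>0$. The discs $\{c\in C:|c-a|\leq|x-a|\}$, for $a\in F$, meet pairwise. They therefore have a common point $c_0$, and $\|x-c_0\|\leq r$. By Lemma \ref{lem:spec}, $\|x-c\|\geq r$ for every $c\in C$. So $x-c_0$ is a Gauss variable over $C$, by \ref{par:gauss} (2).

(3) Let $R$ be the $C^\circ$-algebra generated by the unit ball of $V\otimes C$. It is a finitely generated flat domain with nonempty special fiber, so that fiber has dimension $N$ (\cite[Tag 00QK]{St}). Let $\mathfrak q\subset R$ be the prime of an $N$-dimensional component, and choose a valuation $w$ of $K_C$ dominating $R_{\mathfrak q}$. By Abhyankar's inequality, $w$ has the same value group as $C$, so we may view it as an absolute value extending that of $C$.

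We have $w\leq\|\cdot\|$ on $V\otimes C$. By hypothesis this inequality holds on $F[V]$, and hence on $F[V]\otimes C$. Thus the kernel of $R\to\cA$ is contained in $\mathfrak q$, and $\trdeg_k\cA=N$.
\end{proof}

\begin{Rem}
Not every separated extension is geometrically Abhyankar. If $K$ has a dense subextension of smaller transcendence degree, then so does $K_C$.
\end{Rem}

\section{Automorphisms and homogeneous spaces}\label{sec:aut}

Let $K$ be separated over $F$, and let $G$ be the group of isometric automorphisms of $C$ over $F$. It acts isometrically on $K\otimes C$ through the second factor. It therefore acts on $\cA$ by $\widetilde K$-algebra automorphisms. In the next three lemmas, $H\subset G$ is a subgroup of finite index.

\begin{Lemma}\label{lem:orbit}
For every $c\in C$ there is $\sigma\in H$ with $|\sigma c-c|=\dist(c,F)$.
\end{Lemma}

\begin{proof}
We may assume that $r=\dist(c,F)>0$. If this distance is not attained, choose $b\in C$ with $|b|=r$ and put $c_u=c+ub$. If it is attained at $a_0\in F$, then $r\notin|F^\times|$ because $\widetilde C=k$, and we put $c_u=a_0+u(c-a_0)$. In both cases $u\in F^\circ$ runs over representatives of $k^\times$. We obtain infinitely many elements $c_u$, at mutual distance $r$, such that $|c_u-a|=|c-a|$ for all $a\in F$.

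As $F$ is algebraically closed, $c\mapsto c_u$ defines an isometry $F(c)\to F(c_u)$. Extend it to an isometry $M\to M'$ between the algebraic closures of these fields in $C$. Choose elements $t_i\in C$ whose absolute values form a $\mathbb{Q}$-basis of $\mathbb{R}_{>0}/|M^\times|$. They are Gauss variables over both $M$ and $M'$. So the isometry extends, with $t_i\mapsto t_i$, to the algebraic closures of $M((t_i)_i)$ and $M'((t_i)_i)$. The field $C$ is a maximal immediate extension of both. By \ref{par:quoted} (2), there is $\sigma_u\in G$ with $\sigma_uc=c_u$.

Finally, $\sigma_uH=\sigma_{u'}H$ for some $u\neq u'$, and we take $\sigma=\sigma_u^{-1}\sigma_{u'}$.
\end{proof}

\begin{Lemma}\label{lem:descent}
Let $f\in K\otimes C$ and $\varepsilon>0$. If $\|\sigma f-f\|<\varepsilon$ for all $\sigma\in H$, then $\|f-v\|<\varepsilon$ for some $v\in K$.
\end{Lemma}

\begin{proof}
Let $f\in V\otimes C$. We argue by induction on $\dim_FV$, the case $V=0$ being trivial. Write $V=V'\oplus Fv_0$, and choose $e\in v_0+V'\otimes C$ of minimal norm. Then
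\begin{equation}\label{eq:top}
\|g\|\geq|b|\,\|e\|\qquad\text{for all }b\in C\text{ and }g\in bv_0+V'\otimes C.
\end{equation}
Write $f=ce+f'$ with $f'\in V'\otimes C$. By (\ref{eq:top}), $|\sigma c-c|\,\|e\|<\varepsilon$ for all $\sigma\in H$. So Lemma \ref{lem:orbit} gives $a\in F$ with $\|(c-a)e\|<\varepsilon$. The element $f-av_0-(c-a)e$ lies in $V'\otimes C$ and satisfies the hypothesis of the lemma. By induction it is at distance less than $\varepsilon$ from some $v'\in K$. Take $v=v'+av_0$.
\end{proof}

\begin{Lemma}\label{lem:inv}
We have $\cA^H=\widetilde K$. Moreover, if a nonzero element of $\cA$ spans an $H$-stable $k$-line, then it is a unit of $\cA$.
\end{Lemma}

\begin{proof}
The first claim is Lemma \ref{lem:descent} with $\varepsilon=1$.

For the second, lift the element to $f\in V\otimes C$ with $\dim V$ as small as possible, and write $f=ce+f'$ as in the previous proof. Then $\|ce\|\leq1$ by (\ref{eq:top}). Equality holds, since otherwise $f'$ would be another lift.

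For $\sigma\in H$ there is a unit $u\in F^\circ$ with $\|\sigma f-uf\|<1$. By (\ref{eq:top}), $|\sigma c-uc|<|c|$. It follows that $\|\sigma(f/c)-f/c\|<|c|^{-1}$. Lemma \ref{lem:descent} now gives $v\in K$ with $\|f-v\otimes c\|<1$, and the class of $v^{-1}\otimes c^{-1}$ is the required inverse.
\end{proof}

\begin{Prop}\label{prop:model}
Let $K/F$ be geometrically Abhyankar, and let $Z\subset K^\circ$ be finite. There is a finitely generated $C^\circ$-algebra $R$, with $Z\subset R\subset K_C^\circ$, such that the map $R/C^\oo R\to\widetilde{K_C}$ is injective and has image
$$B[\bar y_1,\ldots,\bar y_m,\bar\tau_1^{\pm1},\ldots,\bar\tau_r^{\pm1}].$$
Here $B$ is a standard smooth $k$-algebra with fraction field $\widetilde K$, and it contains the residues of the elements of $Z$. The elements $\bar y_i,\bar\tau_j$ are algebraically independent over $B$, and $\dim B+m+r=N$.
\end{Prop}

\begin{proof}
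{\em Step 1: a stable model.} By Lemma \ref{lem:indep} and \ref{par:quoted} (3), $K_C^\circ$ is a localization of an algebra $C^\circ[f_1/g_1,\ldots,f_s/g_s]$, where $f_i,g_i\in K\otimes C$ and $\|g_i\|=1$. Choose a finite dimensional subspace $V\subset K$ containing $Z$, with all $f_i,g_i\in V\otimes C$. Let $R_0$ be the $C^\circ$-algebra generated by the unit ball of $V\otimes C$. It is finitely generated and $G$-stable, and its localization at $R_0\cap K_C^\oo$ is $K_C^\circ$.

Put $\bar R_0=R_0/C^\oo R_0$. Let $\mathfrak p$ be the kernel of $\bar R_0\to\cA$, and let $D\subset\cA$ be its image. Since $K_C^\oo=C^\oo K_C^\circ$, we have
\begin{equation}\label{eq:generic}
(\bar R_0)_{\mathfrak p}=\widetilde{K_C}=\Frac D.
\end{equation}

{\em Step 2: a solvable group.} Let $\widetilde V$ be the reduction of the unit ball of $V\otimes C$. It is a $k$-vector space of dimension $\dim_FV$. A complete flag of $V$ induces a complete $G$-stable flag of $\widetilde V$. So the Zariski closure of the image of $G$ in $\mathrm{GL}(\widetilde V)$ is triangular. Let $\bG$ be its identity component, and let $H\subset G$ be the preimage of $\bG$. Then $\bG$ is connected and solvable, $H$ has finite index in $G$, and the image of $H$ is dense in $\bG$.

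The algebras $\bar R_0$ and $D$ are quotients of $\mathrm{Sym}(\widetilde V)$ by $H$-stable ideals. Hence $\bG$ acts algebraically on both. By the Lie--Kolchin theorem, every nonzero stable ideal of $D$ contains an eigenvector of $\bG$.

We claim that
\begin{equation}\label{eq:invariants}
(\Frac D)^{\bG}=\widetilde K.
\end{equation}
The elements of $\widetilde K$ are invariant. Conversely, the ideal of denominators of an invariant element $g$ is stable, so it contains an eigenvector. By Lemma \ref{lem:inv}, this eigenvector is a unit of $\cA$, and then $g\in\cA^H=\widetilde K$.

{\em Step 3: localization.} By \ref{par:quoted} (4), $\Spec D$ has a stable dense open subset $U\simeq Y\times\mathbb{A}^m\times\mathbb{G}_m^r$ with geometric quotient $Y$. By (\ref{eq:invariants}), $k(Y)=\widetilde K$.

Let $I\subset D$ be the ideal of the complement of $U$, and let $J\subset\bar R_0$ be the annihilator of $\mathfrak p$. Both ideals are stable, and $J\not\subset\mathfrak p$ by (\ref{eq:generic}). Choose $s\in J$ whose image in $D$ is an eigenvector lying in $JI$. Then $\bar R_0[1/s]=D[1/s]$. The spectrum of this ring is a stable affine open subset of $U$, so it equals $Y_1\times\mathbb{A}^m\times\mathbb{G}_m^r$ for an affine open subset $Y_1\subset Y$.

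Invert one more nonzero function on $Y_1$, so that its coordinate ring becomes a standard smooth algebra $B$. Let $R$ be obtained from $R_0$ by inverting lifts of these two elements. The lifts have norm $1$, so $R\subset K_C^\circ$. The residues of the elements of $Z$ lie in $\widetilde K\cap B[\bar y,\bar\tau^{\pm1}]=B$.
\end{proof}

\section{Reduction to potentially Abhyankar valuations}\label{sec:reduction}

In this section $\Lambda$ is a nontrivially valued field and $K/\Lambda$ is finitely generated. A basic example is $\Lambda=k((t))$, which is spherically complete.

\begin{Def}
The extension $K/\Lambda$ is {\em potentially Abhyankar} if it has a core $E$ such that $K\overline E/\overline E$ is geometrically Abhyankar.
\end{Def}

\begin{Def}\label{def:stable}
The extension $K/\Lambda$ is {\em stably uniformizable} if the following holds. Let $z$ be a finite tuple in $K^\circ$, let $f$ be a finite tuple of polynomials over $\Lambda^\circ$ with $f(z)=0$, and let $0<\varepsilon<1$. Then there are a Gauss extension $K'/K$, a core $E$ of $K'/\Lambda$, a tuple $\varphi$ of polynomials in $E^\circ+E^\oo[T_1,\ldots,T_h]$, and a point $t\in(K'^\oo)^h$, such that
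$$|\varphi(t)-z|<\varepsilon\qquad\text{and}\qquad|f\circ\varphi|<\varepsilon.$$
\end{Def}

In words, $z$ lies on a polydisc of solutions defined over an Abhyankar field, up to an arbitrarily small error. The error can be removed by the usual Newton argument (compare \cite{El}). The next lemma is included to justify the terminology.

\begin{Lemma}
Let $K/\Lambda$ be separable and stably uniformizable, and let $A\subset K^\circ$ be a finitely generated $\Lambda^\circ$-algebra. Then, for some Gauss extension $K'/K$ and some core $E$ of $K'/\Lambda$, the inclusion $A\subset K'^\circ$ factors through a smooth $E^\circ$-algebra.
\end{Lemma}

\begin{proof}
Write $A=\Lambda^\circ[z]$. By separability, after reordering the variables, there are $f=(f_1,\ldots,f_c)$ and $g$ in $\Lambda^\circ[X]$ with the following properties. The $f_i$ generate the ideal of $z$ in $\Lambda[X,1/g]$, and $(Jg)(z)\neq0$, where $J=\det(\partial f_i/\partial X_j)_{i,j\leq c}$. Choose a nonzero $\pi\in\Lambda^\oo$ such that $u=\pi/(Jg)(z)$ lies in $K^\circ$.

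Apply Definition \ref{def:stable} to the tuple $(z,u)$, the equations $f$ and $UJg-\pi$, and $\varepsilon=|\pi|^4$. Then $(UJg)\circ\varphi=\pi(1+\pi q)$ with $q\in E^\circ[T]$. So $J(\varphi)$ and $g(\varphi)$ divide $\pi$ in the ring $O=E^\circ[T,(1+\pi q)^{-1}]$. In particular, if $M$ is the matrix $(\partial f_i/\partial X_j)_{i,j\leq c}$ evaluated at $\varphi$, then $\pi M^{-1}$ has entries in $O$.

Substitute $X_j=\varphi_j+\pi^2Y_j$ for $j\leq c$, and $X_j=\varphi_j+\pi^3Y_j'$ for $j>c$. The system $\pi^{-2}M^{-1}f=0$ then has coefficients in $O$, and its Jacobian matrix with respect to $Y$ is the identity modulo $\pi$. Invert the determinant of this matrix, and also the element $g(X)/g(\varphi)$, which is $1$ modulo $\pi$. We obtain a smooth $E^\circ$-algebra $S$. It maps to $K'^\circ$, with $T\mapsto t$ and $X\mapsto z$. Since $S$ is flat and $g(X)$ is invertible in $S[1/\pi]$, the ideal of $z$ vanishes in $S$.
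\end{proof}

\begin{Par}{\bf Metric ultraproducts.}
Fix a nonprincipal ultrafilter on $\mathbb{N}$. Limits, and the words ``almost all'', refer to it. The {\em ultraproduct} of a sequence of valued fields is the ring of bounded sequences $(x_i)$ modulo those with $\lim|x_i|=0$. It is a valued field for the absolute value $\lim|x_i|$, and it is algebraically closed if the factors are.

It is always spherically complete. Indeed, take nested discs with centers $c_1,c_2,\ldots$ and radii $r_1>r_2>\cdots$, and represent each $c_j$ by a sequence $(c_{j,i})_i$. Let $j(i)\leq i$ be the largest $j$ such that $|c_{j,i}-c_{j',i}|<r_{j'-1}$ for all $1<j'\leq j$. Then $(c_{j(i),i})_i$ lies in all the discs.
\end{Par}

\begin{Thm}\label{thm:reduction}
Let $n\geq0$. Consider finitely generated extensions, of transcendence defect at most $n$, of spherically complete nontrivially valued fields. If the potentially Abhyankar ones are stably uniformizable, then all of them are.
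\end{Thm}

\begin{proof}
We argue by induction on $n$. For $n=0$, take $E=K$ and $\varphi=z$. Let $\Lambda$ be spherically complete, let $d(K/\Lambda)=n\geq1$, and assume the conclusion for smaller transcendence defect, over all spherically complete nontrivially valued fields.

\medskip
{\em Step 1: lowering the transcendence defect.} Choose a core $E$ of $K/\Lambda$ and an element $w\in K$ transcendental over $E$. Put $F=\overline E$ and $r=\dist(w,F)$. Choose real numbers $r_i>r$ converging to $r$, and let $a_i$ be a Gauss variable of radius $r_i$ over $\overline K$. Set
$$K_i=K(a_i),\qquad E_i=E(w+a_i),\qquad F_i=\overline{E_i}.$$
There is $\alpha_i\in F$ with $|w-\alpha_i|<r_i$. Then $a_i'=w+a_i-\alpha_i\in F_i$ is a Gauss variable over $\overline K$. By \ref{par:gauss} (3), $E_i$ is a core of $K_i/\Lambda$.

We work inside the ultraproduct $\Omega$ of the fields $\overline{K_i}$, which contains $\overline K$ diagonally. Let $\Lambda^*\subset\Omega$ be the ultraproduct of the $E_i$, and put
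$$L=K\Lambda^*,\qquad m=\rho(L/\Lambda^*).$$
Since $E\subset\Lambda^*$, we have $m\leq\trdeg(L/\Lambda^*)\leq n$. We claim that $d(L/\Lambda^*)<n$.

The element $\zeta=(w+a_i)_i$ of $\Lambda^*$ satisfies $|w-\zeta|=r$. If $r=0$, then $w\in\Lambda^*$, so $\trdeg(L/\Lambda^*)<n$ and the claim holds.

Suppose that $r>0$. Then $\dist(w,F_i)\geq r$. Otherwise some $\beta\in F_i$ would satisfy $|\beta-\alpha|=|w-\alpha|$ for all $\alpha\in F$. Then $F(\beta)\simeq F(w)$ would be a transcendental immediate subextension of the Abhyankar extension $F(a_i',\beta)/F$, which is impossible. Now every element of $\Omega$ algebraic over $\Lambda^*$ is represented by elements of the fields $F_i$, as one sees by lifting its minimal polynomial. So $\dist(w,\overline{\Lambda^*})\geq r$. By \ref{par:gauss} (2), $w-\zeta$ is a Gauss variable over $\Lambda^*$. Hence $m\geq1$, and the claim holds again.

\medskip
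{\em Step 2: if $m=n$, then $K/\Lambda$ is potentially Abhyankar.} Put $M=KF$ and $C'=F\Lambda^*$. The field $C'$ is algebraic over $\Lambda^*$, so $MC'/C'$ is Abhyankar of transcendence degree $n$. Its Gauss variables remain Gauss variables over $\widehat{C'}\supset\widehat F$. Hence $M$ is separated over $F$. It remains to see that the absolute value induced by $\Omega$ on $M\otimes_FC'$ is the tensor norm.

Consider first $M\otimes_FF_i$. This is a domain, algebraic over $M[a_i']$, so it embeds in $MF_i$. On it we have $|\cdot|\leq\|\cdot\|$, and the two absolute values agree on $M[a_i']$. Every element of $MF_i$ is a fraction with numerator in $M\otimes F_i$ and denominator in $M[a_i']$. So the inequality holds on the field $MF_i$, and is therefore an equality.

By (\ref{eq:orth}), a family in $M$ which is $\lambda$-orthogonal over $F$ is thus $\lambda$-orthogonal over every $F_i$. Passing to the limit, it is $\lambda$-orthogonal over $C'$ in $\Omega$. As $\lambda>1$ is arbitrary, the two norms on $M\otimes C'$ agree.

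So if $m=n$, the extension $K/\Lambda$ is stably uniformizable by hypothesis. From now on we assume that $m<n$.

\medskip
{\em Step 3: uniformizing over $\Lambda^*$.} Let $z$, $f$ and $\varepsilon$ be given, and choose $\pi\in\Lambda$ with $0<|\pi|<\varepsilon$. The induction hypothesis applies to $L/\Lambda^*$. It gives a Gauss extension $L'=L(b_1,\ldots,b_l)$, a core $E'$ of $L'/\Lambda^*$, a tuple of polynomials $\varphi$ over $E'$, and a tuple $t$ in $L'$, such that
\begin{equation}\label{eq:strict}
|\varphi-\varphi(0)|<1,\qquad|t|<1,\qquad|\varphi(t)-z|<|\pi|,\qquad|f\circ\varphi|<|\pi|.
\end{equation}
These inequalities imply that $|\varphi(0)|\leq1$.

Since $\rho(L'/E')=0$, \ref{par:gauss} (2) gives for each $j$ a monic polynomial $P_j$ over $E'$ with a root $\beta$ such that $|b_j-\beta|<|b_j|$. By the theory of Newton polygons, the existence of such a root is equivalent to
\begin{equation}\label{eq:root}
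|P_j(b_j)|<|P_j(b_j+b_jX)|,
\end{equation}
where the right-hand side is the absolute value of a polynomial in $X$.

Let $\Theta\subset E'$ be the finite set of coefficients of $\varphi$ and of the $P_j$. Let $y$ be a transcendence basis of $E'/\Lambda^*$. It has $m+l$ elements.

\medskip
{\em Step 4: returning to one of the fields $K_i$.} The field $L'$ embeds in the ultraproduct of the Gauss extensions $K_i(b_1,\ldots,b_l)$ with the same radii. Represent $t$, $y$ and each $\theta\in\Theta$ by sequences $t_i$, $y_i$ and $\theta_i$.

Fix a small $\delta>0$. Each $\theta$ is a root of a monic polynomial over $\Lambda^*(y)$. Lifting this polynomial, we see that for almost all $i$ the element $\theta_i$ is at distance less than $\delta$ from an element algebraic over $E_i(y_i)$. Adjoin new Gauss variables $e_\theta$ of radius $\delta$, one for each $\theta\in\Theta$, and put
$$K''=K_i(b,e),\qquad\theta'=\theta_i+e_\theta,\qquad B=E_i\big(y_i,(\theta')_{\theta\in\Theta}\big)\subset K''.$$
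The inequalities (\ref{eq:strict}) and (\ref{eq:root}) are strict and finite in number. So, for $\delta$ small enough and almost all $i$, they remain true when $t$ is replaced by $t_i$ and each $\theta$ by $\theta'$. Fix such $\delta$ and $i$. Let $\varphi'=\sum c_\alpha T^\alpha$ be the resulting tuple of polynomials over $B^\circ$.

Each $b_j$ is at distance less than $|b_j|$ from an element algebraic over $B$, by (\ref{eq:root}). Each $e_\theta$ is at distance less than $|e_\theta|$ from such an element, by construction. So \ref{par:gauss} (3) gives $\rho(B/E_i)=l+\#\Theta$ and $\rho(K''/B)=0$. On the other hand, $\trdeg(B/E_i)\leq m+l+\#\Theta$, and $E_i/\Lambda$ is Abhyankar. Therefore
$$d(B/\Lambda)\leq m<n.$$

\medskip
{\em Step 5: uniformizing the coefficients.} The coefficients of $f\circ\varphi'$ are of the form $Q_\beta(c)$, for polynomials $Q_\beta$ over $\Lambda^\circ$. By (\ref{eq:strict}), $Q_\beta(c)=\pi u_\beta$ with $u_\beta\in B^\circ$. Apply the induction hypothesis to $B/\Lambda$, with the tuple $(c,u)$, the equations $Q_\beta-\pi U_\beta$, and $\varepsilon$. We obtain a Gauss extension $B(e')$, a core $E''$ of it, a point $t'$, and polynomials in new variables $T'$. Let $\psi_\alpha(T')$ be those that correspond to $c_\alpha$.

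Let $K''(e')$ be the Gauss extension of $K''$ with the same radii. It is a Gauss extension of $K$, and $E''$ is a core of it because $\rho(K''/B)=0$. The tuple $\Phi(T,T')=\sum_\alpha\psi_\alpha(T')T^\alpha$ satisfies
$$|\Phi(t_i,t')-z|<\varepsilon\qquad\text{and}\qquad|f\circ\Phi|<\varepsilon.$$
Finally, $|c_\alpha|<1$ for $\alpha\neq0$, so $|\psi_\alpha|<1$ for these $\alpha$. Thus $\Phi$ is constant modulo $E''^\oo$, as Definition \ref{def:stable} requires.
\end{proof}

\section{Local uniformization of geometrically Abhyankar valuations}\label{sec:main}

\begin{Thm}\label{thm:main}
Let $F$ be algebraically closed and nontrivially valued, and let $K/F$ be geometrically Abhyankar of transcendence degree $N$. Then every finite subset $Z$ of $K^\circ$ lies in an $F^\circ$-subalgebra $S\subset K^\circ$, with fraction field $K$, which is \'etale over
\begin{equation}\label{eq:Sigma}
\Sigma=F^\circ[X_1,\ldots,X_{N-r},T_1,T_1',\ldots,T_r,T_r']/\langle T_1T_1'-\gamma,\ldots,T_rT_r'-\gamma\rangle
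\end{equation}
for some $r\geq0$ and some nonzero $\gamma\in F^\circ$. If $K$ and $F$ have the same value group, one can take $r=0$. If $K/F$ is immediate, then $K$ lies in the henselization of a purely transcendental subfield $F(X_1,\ldots,X_N)$.
\end{Thm}

\begin{Rem}
Stability alone gives a smooth model of $K_C$ over $C^\circ$, but this does not suffice. Lemma \ref{lem:spec} preserves absolute values only up to a factor close to $1$. So a coordinate of norm $1$ may specialize to an element just outside $K^\circ$. Proposition \ref{prop:model} shows that the coordinates with this behavior can be taken to be coordinates on lines and punctured lines, where a small rescaling corrects the error. This is the kind of overconvergence familiar from Monsky--Washnitzer algebras.
\end{Rem}

\begin{Par}{\em Proof of Theorem \ref{thm:main}.}
Enlarge $Z$ so that it generates the field $K$ over $F$. Take $C$ as in \ref{par:C}, and $R$ and $B$ as in Proposition \ref{prop:model}.

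\medskip
{\em Step 1: equations over $C$.} Write
$$B=k[X_1,\ldots,X_a]/\langle\bar g_1,\ldots,\bar g_b\rangle,\qquad\text{with }\det(\partial\bar g_i/\partial X_j)_{i,j\leq b}\in B^\times,$$
and lift $\bar g_i$ to $g_i\in F^\circ[X]$. Choose elements $x_i,y_i,\tau_j,\tau_j'\in R$ lifting the generators of $B$ and the elements $\bar y_i$, $\bar\tau_j$, $\bar\tau_j^{-1}$. Put $u=(y,\tau,\tau')$.

Since $B\subset\widetilde K$, there is a tuple $x^0$ in $K^\circ$ with $\|x-x^0\|<1$. For each $z\in Z$, choose $P_z\in F^\circ[X]$ such that $z$ and $P_z(x)$ have the same residue. Subtracting polynomials in $(x,u)$ from a set of generators of $R$, we can write
$$R=C^\circ[x,u,w_1,\ldots,w_l]\qquad\text{with }w_i\in C^\oo R.$$
An element of $R$ with residue zero lies in $C^\oo R$. So there are polynomials $G_i$, $H_j$, $L_i$, $Q_z$, with coefficients in $C^\oo$, such that
\begin{equation}\label{eq:system}
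\begin{aligned}
g_i(x)&=G_i(x,u,w),&\qquad\tau_j\tau_j'&=1+H_j(x,u,w),\\
w_i&=L_i(x,u,w),&z&=P_z(x)+Q_z(x,u,w).
\end{aligned}
\end{equation}
Let $e\geq1$ bound the degrees of $G_i,H_j,L_i,Q_z$. Choose $c\in F$ with $0<|c|<1$, such that all their coefficients have absolute value less than $|c|^e$.

\medskip
{\em Step 2: specialization.} Apply Lemma \ref{lem:spec}, with $\lambda$ close to $1$, to these coefficients and to the entries of $x-x^0$, $u$ and $w$. We obtain a homomorphism $\phi$ with values in $K$, which is the identity on $K$. It sends the coefficients to elements of $F$ of absolute value less than $|c|^e$, and it satisfies
$$|\phi(x)-x^0|<1,\qquad|\phi(u)|<|c|^{-1},\qquad|\phi(w)|<1.$$
Thus the point $\xi=(\phi(x),c\,\phi(u),\phi(w))$ has its coordinates in $K^\circ$. Denote the corresponding variables by $X$, $U=(Y,T,T')$ and $W$.

For each polynomial $Q$ among $G_i,H_j,L_i,Q_z$, put $Q^*(X,U,W)=\phi(Q)(X,U/c,W)$. By the choice of $c$, it has coefficients in $F^\oo$. Applying $\phi$ to (\ref{eq:system}), we find that $\xi$ satisfies
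\begin{equation}\label{eq:descended}
g_i-G_i^*=0,\qquad W_i-L_i^*=0,\qquad T_jT_j'=c^2(1+H_j^*).
\end{equation}
We also find that $z=(P_z+Q_z^*)(\xi)$ for every $z\in Z$.

\medskip
{\em Step 3: the model.} Consider the map from affine space over $F^\circ$ to itself with components
$$(g_i-G_i^*)_{i\leq b},\quad(X_i)_{i>b},\quad Y,\quad T,\quad\big(T_j'/(1+H_j^*)\big)_j,\quad(W_i-L_i^*)_i.$$
Its Jacobian determinant is congruent to $\det(\partial g_i/\partial X_j)_{i,j\leq b}$ modulo $F^\oo$, so it is a unit at $\xi$. The elements $1+H_j^*$ are also units at $\xi$.

Let $S_1$ be the $F^\circ$-algebra defined by (\ref{eq:descended}), with the $1+H_j^*$ and the Jacobian determinant inverted. By base change, $S_1$ is \'etale over an algebra $\Sigma$ of the form (\ref{eq:Sigma}), with $\gamma=c^2$ and $(a-b)+m=N-r$ free variables. The point $\xi$ defines a homomorphism $S_1\to K^\circ$ whose image contains $Z$.

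The ring $\Sigma$ is normal. Indeed, it consists of the elements of $F[X,T^{\pm1}]$ that have absolute value at most $1$ for each of the Gauss absolute values with $|X_i|=1$ and $|T_j|\in\{1,|\gamma|\}$. Hence $S_1$ is a finite product of normal domains, each of transcendence degree $N$ over $F$. The map to $K^\circ$ factors through one of them, say $S$. The image of $S$ generates $K$, which also has transcendence degree $N$. So $S\to K^\circ$ is injective, and the first assertion is proven.

\medskip
{\em Step 4: the smooth case.} Suppose that $|K^\times|=|F^\times|$. View $\Sigma$ as a subring of $K^\circ$, and choose $\alpha_j\in F$ with $|\alpha_j|=|T_j|$. Then
$$\Sigma\subset\Sigma'=F^\circ[X,(T_1/\alpha_1)^{\pm1},\ldots,(T_r/\alpha_r)^{\pm1}]\subset K^\circ.$$
As in Step 3, one factor of $S\otimes_\Sigma\Sigma'$ embeds in $K^\circ$. It contains $S$, and it is \'etale over a polynomial ring. So we can take $r=0$.

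With $r=0$, put $K_0=F(X_1,\ldots,X_N)\subset K$. The localization of $S\otimes_{F^\circ[X]}K_0^\circ$ at the center of the valuation is local-\'etale over $K_0^\circ$. It is therefore a valuation ring of $K$, and so it equals $K^\circ$. If $K/F$ is immediate, then $K$ and $K_0$ have the same residue field, and hence the same henselization. \qed
\end{Par}

\begin{Cor}\label{cor:core}
Let $K/\Lambda$ be finitely generated, with $K$ nontrivially valued. Let $E$ be a core such that $K\overline E/\overline E$ is geometrically Abhyankar, and let $Z\subset K^\circ$ be finite. Then there is a finite extension $E'/E$ with the following properties.
\begin{enumerate}
\item The set $Z$ lies in a smooth $E'^\circ$-subalgebra of $(KE')^\circ$ with fraction field $KE'$.
\item If $\Lambda$ is perfect and trivially valued, then $Z$ lies in a smooth $\Lambda$-subalgebra of $(KE')^\circ$ with fraction field $KE'$.
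\end{enumerate}
\end{Cor}

\begin{proof}
We may assume that $Z$ generates $K$ over $\Lambda$. Since $K\overline E/\overline E$ is immediate, Theorem \ref{thm:main} gives a smooth $\overline E^\circ$-algebra $S\subset(K\overline E)^\circ$ containing $Z$. Being finitely presented, $S$ descends to $E'^\circ$ for some finite extension $E'/E$, together with its embedding and the elements of $Z$. This proves (1).

In case (2), $E'/\Lambda$ is Abhyankar. By \cite[Theorem 1.1]{KK1}, $E'^\circ$ is then a filtered union of smooth $\Lambda$-algebras with fraction field $E'$. The algebra in (1) descends to a smooth algebra over one of them.
\end{proof}

\begin{Rem}
Corollary \ref{cor:core} applies to every potentially Abhyankar extension. After enlarging $E'$, one can expand the elements of $Z$ as power series in \'etale coordinates, rescale, and truncate. This gives the data required in Definition \ref{def:stable}, but over $KE'$ rather than over a Gauss extension of $K$. By Theorem \ref{thm:reduction}, descending these data along $E'/E$ would prove stable uniformization for all rank one valuations over spherically complete nontrivially valued fields. We do not know how to carry out this descent.
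\end{Rem}

\begin{Ex}\label{ex:series}
Let $k$ be algebraically closed of characteristic $p>0$. Let $C=k((t^{\mathbb R}))$ be the field of generalized power series, and let $F$ be the algebraic closure of $k(t)$ in $C$. Choose disjoint infinite sets $\mathcal P_1,\ldots,\mathcal P_n$ of primes different from $p$, and consider the generalized arc
$$c_i=\sum_{\ell\in\mathcal P_i}t^{1-1/\ell},\qquad i=1,\ldots,n.$$

The disc $D_i=\{|X-c_i|\leq|t|\}$ contains no element algebraic over $F(c_j:j\neq i)$. To see this, for $\ell\in\mathcal P_i$ take a character $\chi:\mathbb{R}\to k^\times$ which is nontrivial on $1/\ell$, and trivial on $1/\ell'$ for all other primes $\ell'$. The automorphisms $t^s\mapsto\chi(s)t^s$ fix $t$ and the $c_j$ with $j\neq i$, and under them every element of $D_i$ has infinitely many conjugates.

It follows that $X_i\mapsto c_i$ defines a valuation on $K_0=F(X_1,\ldots,X_n)$. It is immediate over $F$, since $F$ and the $c_i$ lie in $k((t^{\mathbb Q}))$. It also follows, by changing one coordinate at a time, that every point of $D_1\times\cdots\times D_n$, over any valued extension of $C$, defines the same valuation. In particular $K_0$ is separated.

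Let $w$ be the Gauss absolute value of this polydisc on $C[X]$. It restricts to the valuation of $K_0$, so $w\leq\|\cdot\|$. On the other hand, the partial sums of $c_i$ lie in $F$, so $\|X_i-c_i\|\leq|t|$, and hence $\|\cdot\|\leq w$. Thus the $X_i-c_i$ are Gauss variables in $(K_0)_C$, and $K_0/F$ is geometrically Abhyankar.

Now let $K$ be any finite extension of $k(t,X_1,\ldots,X_n)$, for instance a tower of Artin--Schreier and purely inseparable extensions, and extend the valuation to $K$ in any way. Every function field of dimension $n+1$ over $k$ arises like this. The valuation has transcendence defect $n$, which is the largest possible for a nontrivial valuation. By Proposition \ref{prop:class} (1) and Corollary \ref{cor:core}, it admits local uniformization after a finite extension of the one-variable field $k(t)$, for all $n$ and all $p$.
\end{Ex}

\end{document}
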